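\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Proj}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm{Nm}}

\begin{document}

\title{The Hasse Principle on Average for K3 Surfaces and Calabi--Yau Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hasse principle holds for $100\%$ of the members of several families of varieties that are not rationally connected. These include a family of K3 surfaces with ten moduli, for which we also obtain Zariski density of rational points, and the full family of Calabi--Yau double covers of $\Proj^1\times\Proj^m$ for every $m\ge2$. The proof is a statistical form of Swinnerton-Dyer's descent, in which counts of orbits of binary quartic forms take the place of Schinzel's hypothesis. Its last step uses the recently announced $2$-converse theorem for elliptic curves over $\Q$.
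\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem about a family of Diophantine equations is to decide how many of its members have a rational solution. For curves, orbit parametrizations have led to real progress. Bhargava and Shankar \cite{BS} found the average size of the $2$-Selmer group of elliptic curves by counting orbits of binary quartic forms. Bhargava \cite{Bh} then showed that a positive proportion of the curves $y^2=f(x,z)$ of genus one have a rational point, and that a positive proportion violate the Hasse principle.

In higher dimensions, the Hasse principle holds for $100\%$ of Fano hypersurfaces \cite{BLS,BZ}, as Poonen and Voloch conjectured \cite{PV}, and for $100\%$ of conic bundles over $\Proj^1$ \cite{FS} (see also \cite{SS}). All of these varieties are rationally connected.

The next case is that of trivial canonical class. With the arithmetic of curves as their model, Bhargava, Ho, and Kumar \cite{BHK} described many moduli spaces of K3 surfaces as orbit spaces. Skorobogatov \cite{Sk} has conjectured that the Brauer--Manin obstruction accounts for all failures of the Hasse principle on K3 surfaces. The main tool here is Swinnerton-Dyer's method \cite{SD,CSS,Wit}, which in general assumes both Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. Using the $2$-converse theorem \cite{OA1,OA2}, Colliot-Th\'el\`ene and Skorobogatov \cite{CS} have removed both assumptions in two settings. One is that of the Kummer surfaces of product type studied in \cite{SSD,HS}. The other is that of certain pencils of genus one curves whose Jacobians have full rational $2$-torsion and whose singular fibres all lie over rational points. Neither covers a pencil with randomly chosen coefficients.

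This paper treats such pencils, and their analogues over $\Proj^m$. Let $k\geq2$ be even, and let $W=\Sym^4(2)\otimes\Sym^k(m+1)$ be the space of forms $F(x,z;t)$ of bidegree $(4,k)$ on $\Proj^1\times\Proj^m$. We order the integral forms $F$ by their \emph{height}, the largest absolute value of a coefficient. We study the double covers
\[
X_F:\quad y^2=g(t)\,F(x,z;t)
\]
in the following two cases:
\begin{itemize}
\item[(A)] $m=1$, and $g$ is any fixed integral binary quadratic form of nonzero discriminant;
\item[(B)] $m\ge2$, and $g=1$.
\end{itemize}
Table~\ref{tab} describes a smooth model of the general member. We call $F$ \emph{locally soluble} if $gF$ takes a nonzero square value over every completion of $\Q$. For geometrically integral $X_F$, this says that a smooth projective model has points everywhere locally. The locally soluble forms have positive lower density (\S\ref{sec:profiles}).

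\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|l|c|}
\hline
Case & $m$ & $k$ & General member & Section\\
\hline
A & $1$ & $2$ & K3 surface & \S\ref{sec:A}\\
A & $1$ & $\ge4$ & surface of Kodaira dimension $1$ & \S\ref{sec:A}\\
B & $2$ & $6$ & Calabi--Yau threefold & \S\ref{sec:B}\\
B & $\ge3$ & $2m+2$ & Calabi--Yau $(m+1)$-fold & \S\ref{sec:B}\\
B & $\ge2$ & $>2m+2$ & $(m+1)$-fold of Kodaira dimension $m$ & \S\ref{sec:B}\\
\hline
\end{tabular}
\medskip
\caption{The families with nonnegative Kodaira dimension.}
\label{tab}
\end{table}

The surfaces in the first line have $10$ moduli, and their generic N\'eron--Severi lattice is $U(2)\oplus D_4^{\oplus2}$ (cf.\ \cite{Kon}). In particular, the very general one is not a Kummer surface.

\begin{theorem}\label{thm:K3}
Let $g$ be an integral binary quadratic form of nonzero discriminant. For $100\%$ of the locally soluble forms $F$ of bidegree $(4,2)$, the rational points of the K3 surface $y^2=gF$ are Zariski dense.
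\end{theorem}

When $g$ is reducible these surfaces have evident rational points, and the content of the theorem is the density.

\begin{theorem}\label{thm:CY}
Let $m\ge2$ and let $k\ge2$ be even. For $100\%$ of the locally soluble forms $F$ of bidegree $(4,k)$ on $\Proj^1\times\Proj^m$, the variety $y^2=F$ has infinitely many rational points.
\end{theorem}

Note that $k$ may be arbitrarily large compared with $m$. To our knowledge, these are the first theorems establishing the Hasse principle for $100\%$ of a complete linear system of Calabi--Yau threefolds, or of varieties of positive Kodaira dimension, with no built-in rational points.

Both follow from a more precise statement. Call a binary quartic $f$ over $\Q$ \emph{fertile} if $y^2=f$ is a smooth curve with infinitely many rational points. For each place $v$, fix a nonempty open semialgebraic set $\cT_v\subset\Proj^m(\Q_v)$, such as a ball. We require $\cT_v=\Proj^m(\Q_v)$ for all $v$ outside a finite set $S_0$. A vector $t$ \emph{lies over $\cT$} if it defines a point of every $\cT_v$. Our main theorem is as follows.

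\begin{theorem}\label{thm:main}
Assume that we are in case {\rm(A)} or {\rm(B)}. Fix $M\ge1$ and a function $\lambda(H)\to\infty$. Consider the integral forms $F$ of height at most $H$ such that, for every $v$, the form $gF$ takes a nonzero square value at some point of $\Proj^1(\Q_v)\times\cT_v$. For all but $o(H^{\dim W})$ of them, there are at least $M$ points $t\in\Proj^m(\Q)$ over $\cT$, of height at most $\lambda(H)$, for which $g(t)F(x,z;t)$ is fertile.
\end{theorem}

We do not obtain the Hasse principle when $m=1$ and $g=1$; see \S\ref{sec:limit}. For $k=4$ this is family No.~2 of \cite[Table~1]{BHK}, with $18$ moduli. There we prove a uniform version of the potential density theorem of Bogomolov and Tschinkel \cite{BT}.

\begin{theorem}\label{thm:44}
For every $\epsilon>0$ there is a finite set $\cD$ of nonzero integers with the following property. For all $F$ in a set of forms of bidegree $(4,4)$ of lower density at least $1-\epsilon$, one of the K3 surfaces $y^2=dF$, $d\in\cD$, has Zariski dense rational points. In particular, all of these surfaces $y^2=F$ have dense points over a single number field.
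\end{theorem}

All four theorems depend on the $2$-converse theorem, which at present is available only in preprint form. We state it as Theorem~\ref{thm:conv} and use it once, at the end of the proof of Theorem~\ref{thm:twist}. It is also a consequence of the conjectural finiteness of Tate--Shafarevich groups.

The proof has three parts. First, any set of locally soluble quartics of positive density has a subset of positive density that becomes fertile after a bounded quadratic twist. We lower the Selmer rank one prime at a time, following Mazur and Rubin \cite{MR} and the treatment of Kummer surfaces in \cite{SSD,HS}. The primes must be independent of the quartic, so Chebotarev's theorem is replaced by the orbit counts of \cite{BS,BSS}. Second, two fibres of a random $X_F$ are independent once the local data are fixed. A second moment argument, in the spirit of \cite{BLS,SS}, then shows that the fibres of a positive proportion of counterexamples would fill out a set of quartics containing almost no fertile ones. Third, we show that the required twists occur among these fibres. In case (A) the factor $g(t)$ provides them. In case (B) we find them $p$-adically near the cuspidal fibres, and use the equidistribution of Hecke points to control their shape.

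\medskip
\noindent\textbf{Outline.} In \S\ref{sec:prelim} we collect the results that we quote and set up a language for limiting densities. The twisting theorem is proved in \S\ref{sec:twist}, and the independence of fibres in \S\ref{sec:fibres}. Cases (A) and (B) of Theorem~\ref{thm:main} occupy \S\ref{sec:A} and \S\ref{sec:B}. In \S\ref{sec:apps} we deduce the remaining theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Binary quartic forms}\label{sec:quartics}

Let $V$ be the space of forms $f=a_0x^4+a_1x^3z+a_2x^2z^2+a_3xz^3+a_4z^4$. Its invariants are
\begin{align*}
I&=12a_0a_4-3a_1a_3+a_2^2,\\
J&=72a_0a_2a_4+9a_1a_2a_3-27a_0a_3^2-27a_4a_1^2-2a_2^3,
\end{align*}
and its discriminant is $\Delta=(4I^3-J^2)/27$. Composing $f$ with a matrix $\gamma$ multiplies $I$ by $(\det\gamma)^4$ and $J$ by $(\det\gamma)^6$. We say that $f$ and $(\det\gamma)^{-2}f\circ\gamma$ are \emph{equivalent} for $\gamma\in\GL_2(\Q)$.

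If $\Delta(f)\ne0$, the curve $y^2=f$ has Jacobian $E_f:y^2=x^3-27Ix-27J$. The roots of $f$ form a torsor under $E_f[2]$, whose class we denote by $\xi_f$. We use the following standard facts; see \cite[\S3]{BS}.
\begin{itemize}
\item The map $f\mapsto\xi_f$ is a bijection from equivalence classes of locally soluble quartics with given invariants to the $2$-Selmer group $\Sel_2(E_f)$. The curve $y^2=f$ has a rational point if and only if $\xi_f$ comes from $E_f(\Q)$.
\item If $f$ is integral, every element of $\Sel_2(E_f)$ is represented by an integral quartic with the same invariants as $36f$. If $E_f(\Q)[2]=0$, nonzero elements are represented by irreducible quartics.
\item The curve $E_{df}$ is the quadratic twist of $E_f$ by $d$. Under the identification $E_{df}[2]=E_f[2]$ we have $\xi_{df}=\xi_f$.
\end{itemize}

Let $\mathcal N(H)$ be the set of $\GL_2(\Z)$-classes of irreducible integral quartics with $\max(|I|^3,J^2/4)<H^6$.

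\begin{theorem}[\cite{BS}, \cite{BSS}]\label{thm:count}\
\begin{enumerate}
\item[(a)] We have $|\mathcal N(H)|\sim c_0H^5$ with $c_0>0$. The proportion of $\mathcal N(H)$ satisfying a finite set of $\GL_2(\Z)$-invariant congruence conditions tends to the density of these conditions in $V(\hat\Z)$.
\item[(b)] The limit superior of the proportion of $\mathcal N(H)$ with $p^2\mid\Delta$ for some prime $p>Y$ tends to $0$ as $Y\to\infty$.
\item[(c)] The sum of $|\Sel_2(y^2=x^3-27Ix-27J)|^2$, over all $(I,J)\in\Z^2$ with $4I^3\neq J^2$ and $\max(|I|^3,J^2/4)<H^6$, is $O(H^5)$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are \cite[Theorems 2.1, 2.11, 2.13]{BS}. Part (c) follows from the bound on the second moment in \cite[Theorem~1.1]{BSS} by summing over the scalings $(u^4I,u^6J)$.

Let $V(H;Y)$ be the set of integral quartics of height at most $H$ that have Galois group $S_4$, satisfy $|\Delta|\ge H^6/Y$, and have $n^2\nmid\Delta$ for all integers $n>Y$.

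\begin{lemma}\label{lem:mult}\
\begin{enumerate}
\item[(a)] If $f$ and $(\det\gamma)^{-2}f\circ\gamma$ are integral, and $\gamma$ is a primitive integer matrix, then $(\det\gamma)^2\mid\Delta(f)$.
\item[(b)] Each equivalence class contains at most $C(Y)$ elements of $V(H;Y)$, where $C(Y)$ does not depend on $H$.
\item[(c)] Given $\epsilon>0$, there is a $Y$ such that, for large $H$, at most $\epsilon H^5$ integral quartics of height at most $H$ lie outside $V(H;Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) we may assume $\gamma=\mathrm{diag}(1,n)$. Then $n^2\mid a_0$ and $n\mid a_1$, and the polynomial $\Delta$ lies in the ideal $(a_0,a_1^2)$.

The group $\mathrm{PGL}_2(\R)$ acts properly on $\{\Delta\neq0\}$. So a matrix relating two elements of $V(H;Y)$ lies in a compact subset of $\mathrm{PGL}_2(\R)$ depending only on $Y$. By (a), its primitive integral multiple has determinant at most $Y$ in absolute value. This proves (b).

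For (c), the forms with Galois group other than $S_4$ have density zero, and those with $|\Delta|<H^6/Y_1$ have small density when $Y_1$ is large. By properness, each $\GL_2(\Z)$-class contains boundedly many of the others. Hence Theorem~\ref{thm:count}(b) shows that few of them have $p^2\mid\Delta$ for a prime $p>Y_2$, if $Y_2$ is large. Finally, few forms have $\Delta$ divisible by a high power of a prime $p\le Y_2$.
\end{proof}

\subsection{Selmer groups and Hecke points}

\begin{theorem}[$2$-converse theorem; {\cite[Theorem 1.1]{OA1}}, \cite{OA2}]\label{thm:conv}
If the $2^\infty$-Selmer group of an elliptic curve $E/\Q$ has corank $1$, then $E(\Q)$ has rank $1$.
\end{theorem}

The next lemma is a case of the method of \cite[\S3]{MR}.

\begin{lemma}\label{lem:MR}
Let $E/\Q$ be an elliptic curve, and let $p$ be an odd prime of good reduction with $|E(\Q_p)[2]|=2$. Suppose that $p$ is a square in $\Q_2$, and in $\Q_\ell$ for every prime $\ell$ whose square divides the discriminant of a given integral model of $E$. If the restriction map $\mathrm{loc}_p:\Sel_2(E)\to H^1(\Q_p,E[2])$ is nonzero, then its kernel has index $2$ and equals the $2$-Selmer group of the twist $E^{(p)}$.
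\end{lemma}

\begin{proof}
Let $L_v$ and $L'_v$ be the Kummer images of $E$ and $E^{(p)}$ in $H^1(\Q_v,E[2])$. By \cite[Lemmas 2.10, 2.11]{MR}, we have $L_v=L_v'$ for $v\ne p$, and $L_p\cap L'_p=0$. Also $|L_p|=2$. Thus the kernel has index $2$ and lies in $\Sel_2(E^{(p)})$.

Choose $\sigma\in\Sel_2(E)$ whose restriction generates $L_p$, and let $\sigma'\in\Sel_2(E^{(p)})$. Each $L_v$ is its own orthogonal complement under the Tate pairing. By global reciprocity, $\mathrm{loc}_p\sigma'$ is orthogonal to $\mathrm{loc}_p\sigma$. So it lies in $L_p\cap L_p'=0$, and $\sigma'$ is in the kernel.
\end{proof}

For a prime $q$, let $\Gamma_q$ be the set of primitive integer $2\times2$ matrices of determinant $q^2$. It consists of $q^2+q$ cosets of $\SL_2(\Z)$.

\begin{theorem}[\cite{COU}, \cite{EO}]\label{thm:hecke}
Let $\psi$ be a compactly supported continuous function on $\SL_2(\R)\times\SL_2(\Z/N\Z)$. As $q\to\infty$ through primes congruent to $1$ modulo $N$,
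\[
\frac1{q^2+q}\sum_{\gamma\in\Gamma_q}\psi(\gamma/q,\ \gamma\bmod N)\longrightarrow\int\psi,
\]
where Haar measure is normalized so that $\SL_2(\Z)$ has covolume $1$.
\end{theorem}

This is the equidistribution in $\SL_2(\R)/\Gamma(N)$ of the Hecke points attached to $\mathrm{diag}(q,q^{-1})$.

\subsection{Profiles}\label{sec:profiles}

For a lattice $L$ of rank $r$, put $L_\A=(L\otimes\R)\times(L\otimes\hat\Z)$. We give it the Haar measure $\mu$ for which $L$ has covolume $1$. A \emph{box} is the product of a real box and a congruence class. A \emph{test function of level $N$} is a compactly supported continuous function of the real coordinate and the residue modulo $N$.

Let $H$ run through a sequence tending to infinity. We say that a family of sets $A=A(H)\subset L$ has \emph{profile} $\phi\in L^\infty(L_\A)$ if
\[
H^{-r}\sum_{x\in A}\psi(x/H,\,x)\longrightarrow\int\phi\,\psi
\]
for all test functions $\psi$. The same then holds for test functions multiplied by indicator functions of boxes. By weak compactness, any countable collection of families has profiles along a subsequence, and these satisfy $0\le\phi\le1$. For $\Lambda>0$, the profile of a fixed set along the sequence $\Lambda H$ is
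\[
\phi_\Lambda(x_\infty,x_{\rm fin}):=\phi(\Lambda x_\infty,x_{\rm fin}).
\]

Profiles have two formal properties.
\begin{itemize}
\item[(P1)] If $A$ and $A'$ have profiles $\phi$ and $\phi'$, then $A\times A'$ has profile $\phi\otimes\phi'$.
\item[(P2)] If $\pi:L'\to L$ has finite cokernel and $A\subset L$ has profile $\phi$, then $\pi^{-1}(A)$ has profile $\phi\circ\pi$.
\end{itemize}
The first holds because test functions are approximated by sums of products. For the second, factor $\pi$ as a split surjection, to which (P1) applies, followed by an inclusion of finite index, which is a congruence condition.

For an integer $a\ne0$, let $\cL^a\subset V_\A$ be the set of $f=(f_v)$ such that $y^2=af_v$ is smooth and soluble over $\Q_v$ for every $v$.

\begin{lemma}\label{lem:els}
The set of integral $f$ such that $af$ is locally soluble has profile $1_{\cL^a}$. Moreover, $\cL^a$ meets $\{|f_\infty|<\epsilon\}$ in a set of positive measure for every $\epsilon>0$.
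\end{lemma}

\begin{proof}
Solubility over $\Q_v$ is locally constant on $\{\Delta\neq0\}$, and it holds on a nonempty open set, which is a cone if $v=\infty$. Suppose that $p\nmid a$ and $p^2\nmid\Delta(f)$. Then $f$ is not a constant times a square modulo $p$. So if $p$ exceeds an absolute constant, Weil's bound shows that $af$ is soluble over $\Q_p$. Since $p^2\mid\Delta$ has probability $O(p^{-2})$, the product of the local densities converges. Lemma~\ref{lem:mult}(c) shows that the large primes exclude few integral forms.
\end{proof}

If $t$ is a primitive integer vector, the map $F\mapsto F(x,z;t)$ from $W(\Z)$ to $V(\Z)$ is surjective. By (P2) and Lemma~\ref{lem:els}, a fixed fibre with $g(t)\neq0$ is locally soluble for a positive proportion of $F$. So the locally soluble $F$ have positive lower density.

\subsection{Notation and conventions}
\begin{itemize}
\item We write $F(t)$ for the quartic $F(x,z;t)$. Points of $\Proj^m(\Q)$ are represented by primitive integer vectors.
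\item A quartic has \emph{type $(1,1,2)$}, respectively \emph{type $(4)$}, modulo $p$ if it is squarefree modulo $p$ with irreducible factors of these degrees. For squarefree $d$, we let $U_d$ be the set of quartics of type $(1,1,2)$ modulo every prime dividing $d$.
\item A set of primes is \emph{abundant} if, for every $N$, it contains infinitely many primes congruent to $1$ modulo $N$.
\item We write $\phi^a$ for the profile of the set of integral $f$ such that $af$ is fertile. It depends only on $a$ modulo squares. Whenever these profiles appear, the sequence of heights is chosen so that they all exist.
\end{itemize}

\section{Twists of binary quartics: $\Sym^4(2)$}\label{sec:twist}

In this section we prove the arithmetic result on which everything else rests. It is essential that $c$ and $R$ below do not depend on $\cP$.

\begin{theorem}\label{thm:twist}
For every $\delta>0$ there exist $c>0$ and $R$ with the following property. Each abundant set $\cP$ admits a finite set $\cD$ of squarefree products of at most $R$ primes of $\cP$ such that, for all large $H$, the following holds. If $A$ is any set of at least $\delta H^5$ locally soluble integral quartics of height at most $H$, then for some $d\in\cD$ there are at least $cH^5$ forms $f\in A\cap U_d$ with $df$ fertile.
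\end{theorem}

\subsection{Frobenius statistics}

For a prime $p\geq5$, define $\chi_p(f)$ to be $1$ if $f$ has type $(1,1,2)$ modulo $p$, to be $-1$ if $f$ has type $(4)$, and to be $0$ otherwise. Each of the two types is taken by exactly $(p-1)p^2(p^2-1)/4$ elements of $V(\F_p)$. Thus $\chi_p$ has mean $0$, and $\chi_p^2$ has mean $\frac12(1-p^{-1})(1-p^{-2})$, which exceeds $9/20$ when $p>25$.

Given a set $\cP'$ of $T$ primes greater than $25$, call a quartic $f$ \emph{typical} if
\[
\Bigl|\sum_{p\in\cP'}\chi_p(f)\Bigr|\le\frac T{20}
\qquad\text{and}\qquad
\sum_{p\in\cP'}\chi_p(f)^2\ge\frac{2T}5.
\]
By Theorem~\ref{thm:count}(a) and Chebyshev's inequality, for large $H$,
\begin{equation}\label{eq:typical}
\#\{\text{atypical classes in }\mathcal N(H)\}=O(H^5/T),
\end{equation}
with an absolute implied constant.

Now let $f$ be integral. For $\sigma\in\Sel_2(E_f)$, choose an integral representative $f_\sigma$ with the invariants of $36f$, and put $\chi_p(\sigma)=\chi_p(f_\sigma)$. This vanishes for all $\sigma$ unless $\Delta(f)$ is a quadratic nonresidue modulo $p$. In the latter case $E_f$ has good reduction at $p$, we have $|E_f(\Q_p)[2]|=2$, and the local Kummer image has order $2$. Moreover $\mathrm{loc}_p\sigma=0$ exactly when $f_\sigma$ has a root in $\Proj^1(\Q_p)$, that is, when $\chi_p(\sigma)=1$. So $\chi_p$ is then a character of $\Sel_2(E_f)$.

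\subsection{Lowering the Selmer rank}

\begin{proof}[Proof of Theorem $\ref{thm:twist}$]
By Lemma~\ref{lem:mult}(c), we may choose $Y\geq25$ so that at most $\delta H^5/4$ elements of $A$ lie outside $V(H;Y)$. Discard them, and put $C=C(Y)$. The number of remaining forms with the same invariants as a given $f$ is at most $C|\Sel_2(E_f)|$. By Theorem~\ref{thm:count}(c), those with $|\Sel_2(E_f)|>2^R$ therefore number $O(C2^{-R}H^5)$. Choose $R$ so that this is at most $\delta H^5/4$, and discard these as well.

At least $\delta H^5/2$ forms are left, and at most $C2^R$ of them share any given invariants. Each has $\xi_f\ne0$ and $E_f(\Q)[2]=0$. So there are an $s$ with $1\le s\le R$ and a set $A_0$ of at least $\delta H^5/2R$ of these forms with $\dim\Sel_2(E_f)=s$.

Put $\delta_i=\delta/(2R\cdot32^i)$ and $\cD_0=\{1\}$. Given $\cD_i$, let $\cP_{i+1}\subset\cP$ consist of $T$ primes congruent to $1$ modulo $8\cdot Y!\cdot\prod_{d\in\cD_i}d$, and put $\cD_{i+1}=\{dp:d\in\cD_i,\ p\in\cP_{i+1}\}$. The number $T$ will be chosen below in terms of $\delta$ and $\cD_i$ only.

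We claim that for each $i\le s-1$ there are a $d\in\cD_i$ and a set $A_i\subset A_0\cap U_d$ of at least $\delta_iH^5$ forms such that
\[
\xi_f\in\Sel_2(E_{df})\quad\text{and}\quad\dim\Sel_2(E_{df})=s-i\qquad\text{for all }f\in A_i.
\]
This holds for $i=0$. Suppose that it holds for some $i\leq s-2$.

The nonzero elements of $\Sel_2(E_{df})$, for $f\in A_i$, are represented by classes in $\mathcal N(C'H)$, where $C'$ depends only on $\cD_i$. Such a class determines the invariants of $f$, so it arises from at most $C2^R$ forms $f$. By \eqref{eq:typical}, we may choose $T$ so large that, for at least half of the $f\in A_i$, all of these representatives are typical for $\cP_{i+1}$.

For such an $f$, write $\xi=\xi_f$ and pick $\sigma\in\Sel_2(E_{df})$ with $\sigma\neq0,\xi$. The number of $p\in\cP_{i+1}$ with $\chi_p(\xi)=1$ and $\chi_p(\sigma)=-1$ is
\[
\frac14\sum_{p\in\cP_{i+1}}\bigl(\chi_p(\xi)^2+\chi_p(\xi)-\chi_p(\sigma)-\chi_p(\xi+\sigma)\bigr)\ \ge\ \frac14\Bigl(\frac25-\frac3{20}\Bigr)T=\frac T{16}.
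\]
Hence a single prime $p$ has this property for a set $A_{i+1}\subset A_i$ of at least $|A_i|/32$ forms. These forms lie in $U_{dp}$.

If $\ell^2$ divides the discriminant of $E_{df}$, then $\ell\le Y$ or $\ell\mid d$. By construction $p$ is a square in $\Q_\ell$ for all such $\ell$, including $\ell=2$. So Lemma~\ref{lem:MR} shows that $\Sel_2(E_{dpf})$ has index $2$ in $\Sel_2(E_{df})$ and still contains $\xi$. This proves the claim.

For $i=s-1$ and $f\in A_i$ we have $\Sel_2(E_{df})=\{0,\xi_f\}$ and $E_{df}(\Q)[2]=0$. By the Cassels pairing, the $2^\infty$-Selmer corank is congruent to $\dim\Sel_2$ modulo $2$ and is no larger, so it equals $1$. By Theorem~\ref{thm:conv}, $E_{df}(\Q)$ has rank $1$. It therefore maps onto the Selmer group, and $df$ is fertile. We may take $c=\delta_R$ and $\cD=\cD_0\cup\dots\cup\cD_{R-1}$.
\end{proof}

We will mostly use the theorem in the following form.

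\begin{corollary}\label{cor:twist}
Let $u\ge0$ be an integrable function on $V_\A$ with $\int_{\cL^a}u>0$. There exist $c>0$ and $R$ such that each abundant set $\cP$ admits a finite set $\cD$ of squarefree products of at most $R$ of its primes with
\[
\max_{d\in\cD}\int_{U_d}u\,\phi^{ad}_\Lambda\ \ge\ c\qquad\text{for all }\Lambda>0.
\]
\end{corollary}

\begin{proof}
Choose $\eta,b>0$ and a set $\mathcal A\subset\cL^a$ of positive measure on which $u\ge\eta$ and $|f_\infty|\le b$. Let $\mathcal A'\subset\{|f_\infty|\le b\}$ be a finite union of boxes with $\mu(\mathcal A\,\triangle\,\mathcal A')\le\mu(\mathcal A)/2$. Consider the locally soluble forms $af$ with $(f/\Lambda H,f)\in\mathcal A'$. They have height at most $H'=|a|b\Lambda H$. By Lemma~\ref{lem:els}, for large $H$ they number at least $\delta H'^5$, where $\delta=\mu(\mathcal A)/3|ab|^5$.

Theorem~\ref{thm:twist} now gives $\max_{d\in\cD}\int_{\mathcal A'\cap U_d}\phi_\Lambda^{ad}\ge c_1>0$. Here $c_1$ and $R$ depend only on $\mathcal A$, $a$ and $b$, and $\cD$ depends only on these and on $\cP$. Letting $\mathcal A'$ tend to $\mathcal A$ in measure gives the result with $c=\eta c_1$.
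\end{proof}

\section{Fibres of a random form: $\Sym^4(2)\otimes\Sym^k(m+1)$}\label{sec:fibres}

From now until the end of \S\ref{sec:B} we assume that Theorem~\ref{thm:main} is false. Let $B(H)$ be the set of exceptional forms of height at most $H$. Along a suitable sequence of heights, all the profiles $\phi^a$ exist and $B(H)$ has a nonzero profile $\beta$. This profile is supported on $Q=\{F\in W_\A:|F_\infty|\le1\}$. Put $r=\dim W$.

\subsection{Independence}

\begin{proposition}\label{prop:indep}
For each $c>0$, only finitely many $t\in\Proj^m(\Q)$ over $\cT$ with $g(t)\neq0$ satisfy
\[
\int\beta(F)\,\phi^{g(t)}(F(t))\,dF\ \ge\ c.
\]
\end{proposition}

\begin{proof}
Let $t_1,\dots,t_T$ be distinct such points. Let $\nu(F)$ be the number of $i$ for which $g(t_i)F(t_i)$ is fertile, and put $\Phi(F)=\sum_i\phi^{g(t_i)}(F(t_i))$. For $i\ne j$, the map $F\mapsto(F(t_i),F(t_j))$ has finite cokernel. By (P1) and (P2), the set of $F$ whose $i$th and $j$th fibres are both fertile has profile $\phi^{g(t_i)}(F(t_i))\,\phi^{g(t_j)}(F(t_j))$. Expanding the square, we find for any test function $\psi$ that
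\[
\lim H^{-r}\sum_{|F|\le H}\bigl(\nu(F)-\psi(F/H,F)\bigr)^2\ \le\ \int_Q(\Phi-\psi)^2+T\mu(Q).
\]
The last term bounds the contribution of the diagonal $i=j$.

For large $H$ all the $t_i$ have height at most $\lambda(H)$, so $\nu<M$ on $B(H)$. By the Cauchy--Schwarz inequality,
\[
\int\beta\psi\ \le\ M\mu(Q)+\mu(Q)^{1/2}\Bigl(\int_Q(\Phi-\psi)^2+T\mu(Q)\Bigr)^{1/2}.
\]
Letting $\psi\to\Phi$ in $L^2(Q)$ gives $cT\le\int\beta\Phi\le(M+\sqrt T)\mu(Q)$. This bounds $T$.
\end{proof}

An \emph{adelic direction} is a pair $\tau=(\tau_\infty,\tau_{\rm fin})$, where $\tau_\infty\in\R^{m+1}$ is nonzero and $\tau_{\rm fin}\in\hat\Z^{m+1}$ is primitive at every prime. Let $h_\tau\in L^1(V_\A)$ be the density of the pushforward of $\beta\,dF$ under $F\mapsto F(\tau)$.

The group $\GL_{m+1}(\R)\times\GL_{m+1}(\hat\Z)$ acts transitively on adelic directions, with open orbit maps, and it acts continuously on $L^1(W_\A)$. Hence \emph{the map $\tau\mapsto h_\tau$ is continuous in $L^1$}.

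We regard a primitive integer vector $t$ as the direction $(t,t)$, and we write $t^\Lambda=(\Lambda^{-1/k}t,\,t)$ for $\Lambda>0$. Since $F$ has degree $k$ in $t$,
\begin{equation}\label{eq:rescale}
\int\beta(F)\,\phi^a(F(t))\,dF=\int h_{t^\Lambda}\,\phi^a_\Lambda .
\end{equation}

\subsection{A locally soluble fibre}

\begin{proposition}\label{prop:t0}
There is a primitive vector $t_0$ over $\cT$ such that $a:=g(t_0)$ is nonzero and $\int_{\cL^a}h_{t_0}>0$.
\end{proposition}

\begin{proof}
The condition imposed on $F$ at $v$ in Theorem~\ref{thm:main} is semialgebraic, so its boundary has measure zero. Hence almost every $F$ in $\mathcal B=\{\beta>0\}$ satisfies it at every $v$. For almost every such $F$, the polynomial $\Delta(F_v(t))$ is nonzero for each $v$. So at each $v$ there is a nonempty open set of $t\in\cT_v$ whose fibres are smooth and soluble.

Let $S$ be a finite set of places containing $S_0$, $\infty$, $2$, and in case (A) the primes dividing the discriminant of $g$. Write $F=(F_S,F^S)$ accordingly. By martingale convergence, if $S$ contains all primes up to a large enough bound, there is a set of $F_S$ of positive measure over which the slice of $\mathcal B$ has measure greater than $3/4$.

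Let $\Theta$ be the set of primitive $t$ such that $g(t)\ne0$ and $g(t)$ has odd valuation at no more than one prime outside $S$. We claim that $\Theta$ is dense in $\prod_{v\in S}\Proj^m(\Q_v)$. In case (B) this is weak approximation. In case (A), take local points $t_v$ with $g(t_v)\neq0$. Dirichlet's theorem gives a prime $q\notin S$ and an integer $a'=\pm q\prod_{p\in S}p^{e_p}$ lying in $g(t_v)\Q_v^{\times2}$ for all $v\in S$. The conic $g(t)=a'w^2$ is soluble at every place other than $q$, so it has a rational point. Weak approximation on the conic proves the claim.

Since $\Theta$ is countable, a single $t_0\in\Theta$ over $\cT$ has smooth and soluble fibres at all $v\in S$ for a set of the above $F_S$ of positive measure. For $p\notin S$, the quartic $F_p(t_0)$ is uniformly distributed in $V(\Z_p)$. If $g(t_0)$ has even valuation at $p$, the fibre is soluble with probability $1-O(p^{-2})$, as in Lemma~\ref{lem:els}. At the one remaining prime, it is soluble whenever $F_p(t_0)$ has a simple root modulo $p$, which has probability $5/8+O(1/p)$. So if $S$ was taken large enough, the fibre is soluble at all $p\notin S$ with probability greater than $1/2$. This event meets each of our slices in a set of positive measure.
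\end{proof}

We fix $t_0$ and $a$ as in the proposition, and write $h=h_{t_0}$.

\section{Twisted pencils: $\Sym^4(2)\otimes\Sym^k(2)$}\label{sec:A}

In this section we prove Theorem~\ref{thm:main} in case (A). We must produce many twists among fibres that lie close to $t_0$ and have the same size.

\subsection{Values of the quadratic form}

\begin{lemma}\label{lem:values}
Let $\mathcal U$ be a neighbourhood of $t_0$ in the space of adelic directions. There is an abundant set $\cP$ with the following property. For every squarefree product $d$ of primes of $\cP$, and all sufficiently large $\Lambda$, there is a primitive $t\in\Z^2$ with $t^\Lambda\in\mathcal U$ and $g(t)\in ad\,\Q^{\times2}$.
\end{lemma}

\begin{proof}
After an integral change of variables we may assume $t_0=(1,0)$. Let $b$ be the middle coefficient of $g$ and $D$ its discriminant. We may assume that $\mathcal U$ is given by a real ball and a congruence modulo $N$, where $2aD\mid N$.

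Let $\mathcal O=\Z[\theta]/(\theta^2-D)$. For $\alpha=X+Y\theta$, put $t(\alpha)=(X-bY,\,2aY)$. Then
\[
t(1)=t_0\qquad\text{and}\qquad g(t(\alpha))=a\,\Nm(\alpha).
\]
If $\alpha\equiv1\pmod N$, then $t(\alpha)\equiv t_0\pmod N$, and $t(\alpha)$ is primitive whenever $\gcd(X,Y)=1$.

Let $\cP$ be the set of primes of the form $p=\Nm(\pi_p)$, where $\pi_p\equiv1\pmod N$ and $\pi_p$ lies in the identity component of $(\mathcal O\otimes\R)^\times$. This set is abundant. If $D$ is not a square, it contains the primes that split completely in any sufficiently large narrow ray class field of $\Q(\sqrt D)$. If $D=e^2$, it contains every $p\equiv1\pmod{2eN}$, as we may take $\pi_p=\frac{p+1}2+\frac{p-1}{2e}\theta$.

Put $\pi_d=\prod_{p\mid d}\pi_p$, and choose a square root of $\pi_d^{-1}$ in $\mathcal O\otimes\R$. For large $\Lambda$, M\"obius inversion shows that there is a primitive $\gamma\in\mathcal O$ with $\gamma\equiv1\pmod{Nd}$ and with $\Lambda^{-1/2k}\gamma$ as close as we like to this square root. Let $\alpha=\pi_d\gamma^2$. Then $\Lambda^{-1/k}\alpha$ is close to $1$, we have $\alpha\equiv1\pmod N$, and $\Nm(\alpha)\in d\,\Q^{\times2}$.

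It remains to see that no prime $\ell$ divides $\alpha$. This is clear if $\ell\mid N$. If $\ell\mid d$, then $\alpha\equiv\pi_d\pmod\ell$, and $\ell\nmid\pi_d$ because $\Nm(\pi_d)=d$ is squarefree. Otherwise $\mathcal O/\ell$ is reduced, $\pi_d$ is a unit in it, and $\gamma$ is nonzero in it. So $t=t(\alpha)$ has the required properties.
\end{proof}

\subsection{Completion of the argument}

\begin{proof}[Proof of Theorem $\ref{thm:main}$ in case {\rm(A)}]
Apply Corollary~\ref{cor:twist} with $u=h$ to obtain $c>0$. Choose a neighbourhood $\mathcal U$ of $t_0$ such that every $\tau\in\mathcal U$ lies over $\cT$ and satisfies $\|h_\tau-h\|_1\le c/2$. Let $\cP$ be given by Lemma~\ref{lem:values}, and let $\cD$ be the corresponding finite set from Corollary~\ref{cor:twist}.

For each large $\Lambda$ there is a $d\in\cD$ with $\int h\,\phi^{ad}_\Lambda\ge c$. There is then a primitive $t$ with $t^\Lambda\in\mathcal U$ and $g(t)\in ad\,\Q^{\times2}$. By \eqref{eq:rescale},
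\[
\int\beta(F)\,\phi^{g(t)}(F(t))\,dF=\int h_{t^\Lambda}\,\phi_\Lambda^{ad}\ \ge\ c/2.
\]
As $\Lambda\to\infty$, the height of $t$ tends to infinity. This contradicts Proposition~\ref{prop:indep}.
\end{proof}

\section{Higher-dimensional bases: $\Sym^4(2)\otimes\Sym^k(m+1)$ with $m\ge2$}\label{sec:B}

We now prove Theorem~\ref{thm:main} in case (B), so that $g=a=1$. Write $\phi=\phi^1$.

Let $\tau$ be an adelic direction over $\cT$. For large $\Lambda$, there are primitive vectors $t$ with $t^\Lambda$ arbitrarily close to $\tau$. So Proposition~\ref{prop:indep}, equation \eqref{eq:rescale}, and the continuity of $h_\tau$ give
\begin{equation}\label{eq:null}
\lim_{\Lambda\to\infty}\int\beta(F)\,\phi_\Lambda(F(\tau))\,dF=0.
\end{equation}
We will contradict this by moving $\tau$ at a few auxiliary primes, so that the fibres become twists of other quartics.

\subsection{Fibres near the cuspidal locus}

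For $p\ge5$ and $e\in\{1,2\}$, let $Z_{p,e}\subset V(\Z_p)$ be the set of $f$ whose reduction has a triple root and a simple root, and for which $p^{2e}\mid I(f)$ and $p^{3e}\mid J(f)$. For $F\in W(\Z_p)$, put
\[
K_{p,e}(F)=p^{5e}\,\mathrm{Prob}\bigl(F(\tau)\in Z_{p,e}\bigr),
\]
where $\tau$ is a uniformly random primitive vector in $\Z_p^{m+1}$. The next lemma is the only place where we use that $m\geq2$.

\begin{lemma}\label{lem:cusp}
We have $\int K_{p,e}(F)^2\,dF\le6$.
\end{lemma}

\begin{proof}
Write $Z=Z_{p,e}$. At the quartic $a_1x^3z$ we have $I=J=0$, $dI=-3a_1\,da_3$ and $dJ=-27a_1^2\,da_4$. So the map $(I,J)$ is smooth at each of the $p^3-p$ quartics over $\F_p$ with a triple root and a simple root. It follows that $\mu(Z)=(1-p^{-2})p^{-5e}$. It also follows that, for $f\in Z$ and $j\ge1$, the proportion of $f+p^jV(\Z_p)$ lying in $Z$ is
\[
p^{-5e+\min(j,2e)+\min(j,3e)}.
\]

The integral is $p^{10e}$ times the probability that $F(\tau)$ and $F(\tau')$ both lie in $Z$, for independent $F,\tau,\tau'$. Suppose that $\tau$ and $\tau'$ define the same point of $\Proj^m$ modulo $p^j$ but not modulo $p^{j+1}$. This has probability at most $p^{-mj}$. Since $Z$ is stable under scaling by units, we may assume that $\tau=(1,0,\dots,0)$ and $\tau'=(1,p^j,0,\dots,0)$. Then $F(\tau)$ is uniform in $V(\Z_p)$, and given $F(\tau)$, the quartic $F(\tau')$ is uniform in $F(\tau)+p^jV(\Z_p)$. Therefore
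\[
\int K_{p,e}^2\ \le\ 1+\sum_{j\ge1}p^{-mj+\min(j,2e)+\min(j,3e)}.
\]
As $m\ge2$, each term with $j\le2e$ is at most $1$, and each term with $j>2e$ is at most $p^{2e-j}$. The total is at most $2e+2\le6$.
\end{proof}

Let $0<\epsilon<1$. Choose a test function $\beta'\ge0$, supported in $\{|F_\infty|\le2\}$, with $\|\beta-\beta'\|_2\le\epsilon$. Take its level $N$ to be divisible by $6$ and by the primes in $S_0$. The pushforward of $\beta'\,dF$ under $F\mapsto F(t_0)$ has a density $h'$, which is a test function of level $N$, and $\|h-h'\|_1=O(\epsilon)$. In this section, implied constants are independent of $\epsilon$ and $N$.

We consider integers $n=dq^2$, where $q$ is prime, $d$ is squarefree and prime to $q$, and all prime factors of $n$ are congruent to $1$ modulo $N$. Let $Z_n\subset V_\A$ be defined by the conditions $Z_{p,e}$ for $p^e\,\|\,n$.

\begin{proposition}\label{prop:upper}
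If $d$ has at most $R$ prime factors, then
\[
\limsup_{\Lambda\to\infty}\ n^5\int_{Z_n}h'\,\phi_\Lambda=O\bigl(6^{R/2}\epsilon\bigr).
\]
\end{proposition}

\begin{proof}
Let $\tau$ be uniformly random at the primes dividing $n$, and equal to $t_0$ at all other places. Put $w=n^51_{Z_n}$. The function $\beta'$ does not depend on $F_p$ for $p\mid n$, and $F_p(\tau_p)$ is uniform for each $\tau_p$. Hence
\[
n^5\int_{Z_n}h'\phi_\Lambda=\iint\beta'(F)\,(w\phi_\Lambda)(F(\tau))\,dF\,d\tau .
\]
With $\beta$ in place of $\beta'$, the right side tends to $0$ by \eqref{eq:null} and dominated convergence. Since $0\le\phi_\Lambda\le1$, the error made in this replacement is at most
\[
\int|\beta-\beta'|(F)\prod_{p^e\|n}K_{p,e}(F_p)\,dF .
\]
The Cauchy--Schwarz inequality and Lemma~\ref{lem:cusp} give the bound.
\end{proof}

\subsection{Moving twists into the cuspidal locus}

Fix a nonzero continuous function $\omega:\SL_2(\R)\to[0,1]$, independent of $\epsilon$. We take its support $\Omega$ to be compact and so small that $\Omega\Omega^{-1}$ and $\Omega^{-1}\Omega$ meet $\SL_2(\Z)$ only in the identity. For $u\in L^1(V_\A)$, put
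\[
\tilde u(f)=\int_{\SL_2(\R)\times\SL_2(\hat\Z)}\omega(\gamma_\infty)\,u(f\circ\gamma)\,d\gamma ,
\]
with Haar measure normalized as in Theorem~\ref{thm:hecke}. This group preserves $\mu$ and $\cL^1$. Hence $\int_{\cL^1}\tilde h>0$ and $\|\tilde h-\tilde h'\|_1=O(\epsilon)$.

\begin{proposition}\label{prop:lower}
Let $d$ be a squarefree product of primes congruent to $1$ modulo $N$. There is a finite set $\mathcal Q_d$ of primes congruent to $1$ modulo $Nd$ such that, for every $\Lambda>0$, some $n=dq^2$ with $q\in\mathcal Q_d$ satisfies
\[
n^5\int_{Z_n}h'\,\phi_{n\Lambda}\ \ge\ \int_{U_d}\tilde h'\,\phi^d_\Lambda-\epsilon .
\]
\end{proposition}

\begin{proof}
For $f\in U_d$, choose a root of $f$ modulo each prime dividing $d$. This gives an integer matrix $\gamma_f$ with $\det\gamma_f=d$ and $f\circ\gamma_f\equiv0\pmod d$, which we may take to depend only on $f\bmod d$.

Let $q\equiv1\pmod{Nd}$ be prime and let $n=dq^2$. For $f\in U_d$ with $q\nmid\Delta(f)$, let $\mathcal M_q(f)$ be the set of matrices $\alpha\in\gamma_f\Gamma_q$ with $f\circ\alpha\equiv0\pmod{q^2}$. For all other $f$, let $\mathcal M_q(f)$ be empty. Write $\bar\alpha=\alpha/\sqrt n\in\SL_2(\R)$, and define a test function of level $Nn$ by
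\[
\Psi_q(f)=\sum_{\alpha\in\mathcal M_q(f)}\omega(\bar\alpha)\,h'(f_\infty\circ\bar\alpha,\ f\circ\alpha\bmod N).
\]

\emph{Step 1: the average of $\Psi_q$.} The condition $f\circ\alpha\equiv0\pmod{q^2}$ says that the image of $\alpha$ is a root of $f$ in $\Proj^1(\Z/q^2\Z)$. There are at most four such roots. Each determines $\alpha$ up to right multiplication by $\SL_2(\Z)$, so each contributes at most one $\alpha$ with $\bar\alpha\in\Omega$. Thus the functions $\Psi_q$ are uniformly bounded, and they are supported in a common compact set.

Let $\bar\Psi_q$ be the average of $\Psi_q$ over the $q$-adic coordinate. A given $\alpha\in\gamma_f\Gamma_q$ lies in $\mathcal M_q(f)$ with probability $q^{-2}(1+O(1/q))$. Since $d\equiv1\pmod N$, the pair $(\gamma_f/\sqrt d,\ \gamma_f\bmod N)$ lies in $\SL_2(\R)\times\SL_2(\Z/N\Z)$. So Theorem~\ref{thm:hecke} and the invariance of Haar measure show that $\bar\Psi_q\to\tilde h'1_{U_d}$ pointwise as $q\to\infty$. By boundedness, the convergence also holds in $L^1$.

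The functions $\Psi_q-\bar\Psi_q$ are pairwise orthogonal and bounded in $L^2$. Therefore, for a sufficiently large finite set $\mathcal Q_d$ of sufficiently large primes,
\[
\Bigl\|\frac1{|\mathcal Q_d|}\sum_{q\in\mathcal Q_d}\Psi_q-\tilde h'1_{U_d}\Bigr\|_1\le\epsilon .
\]
It now suffices to prove, for every $q$ and $\Lambda$, that
\begin{equation}\label{eq:inject}
\int\Psi_q\,\phi^d_\Lambda\ \le\ n^5\int_{Z_n}h'\,\phi_{n\Lambda}.
\end{equation}

\emph{Step 2: an injection.} Let $f$ be an integral quartic with $df$ fertile, and let $\alpha\in\mathcal M_q(f)$ satisfy $\bar\alpha\in\Omega$. Put
\[
f^*=n^{-1}f\circ\alpha .
\]
This quartic is integral. It defines the same curve as $df$, so it is fertile.

Its invariants are $n^2I(f)$ and $n^3J(f)$. Let $p^e\,\|\,n$. In suitable coordinates over $\Z_p$ we have $\alpha=\mathrm{diag}(1,p^e)$ and $p^e\mid a_0$, and $a_1$ is a unit because $p\nmid\Delta(f)$. Then $f^*$ reduces to a unit multiple of $x^3(a_0p^{-e}x+a_1z)$. Hence $f^*\in Z_n$. Moreover,
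\[
\frac{f^*}{n\Lambda H}=\frac{f}{\Lambda H}\circ\bar\alpha
\qquad\text{and}\qquad f^*\equiv f\circ\alpha\pmod N .
\]

The map $(f,\alpha)\mapsto f^*$ is injective. Indeed, if $(f_1,\alpha_1)$ has the same image, then $f_1=f\circ\rho$ with $\rho=\alpha\alpha_1^{-1}\in\SL_2(\Z[1/n])$. Since $\Delta(f)$ is prime to $n$, Lemma~\ref{lem:mult}(a) forces $\rho\in\SL_2(\Z)$. But $\rho\in\Omega\Omega^{-1}$, so $\rho=1$.

As $0\le\omega\le1$ and $h'\ge0$, we conclude that
\[
\sum_{df\text{ fertile}}\Psi_q\Bigl(\frac f{\Lambda H},f\Bigr)\ \le\sum_{f^*\in Z_n\text{ fertile}}h'\Bigl(\frac{f^*}{n\Lambda H},f^*\Bigr).
\]
Dividing by $(\Lambda H)^5$ and letting $H\to\infty$ gives \eqref{eq:inject}.
\end{proof}

\subsection{Completion of the argument}

\begin{proof}[Proof of Theorem $\ref{thm:main}$ in case {\rm(B)}]
Apply Corollary~\ref{cor:twist} with $u=\tilde h$ to obtain $c>0$ and $R$. These do not depend on $\epsilon$. Given $\epsilon$, choose $\beta'$ and $N$ as above. Let $\cP$ be the set of primes congruent to $1$ modulo $N$, and let $\cD$ be the corresponding finite set.

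For every $\Lambda$, some $d\in\cD$ has $\int_{U_d}\tilde h'\phi_\Lambda^d\ge c-O(\epsilon)$. By Proposition~\ref{prop:lower}, one of the finitely many integers $n=dq^2$, with $d\in\cD$ and $q\in\mathcal Q_d$, satisfies
\[
n^5\int_{Z_n}h'\phi_{n\Lambda}\ \ge\ c-O(\epsilon).
\]
Letting $\Lambda\to\infty$ and applying Proposition~\ref{prop:upper}, we get $c=O(6^{R/2}\epsilon)$. This is false for small $\epsilon$.
\end{proof}

\section{Applications and connections}\label{sec:apps}

Theorem~\ref{thm:CY} is case (B) of Theorem~\ref{thm:main} with $M=1$ and $S_0$ empty. We now prove the two statements on Zariski density.

\subsection{Zariski density on K3 surfaces}

We use the familiar device of passing between two fibrations (cf.\ \cite{BT}).

\begin{lemma}\label{lem:dense}
Let $X$ be the surface $y^2=G(x,z;t)$ over $\Q$, where $G$ has bidegree $(4,4)$. Assume that the projection to the $(x:z)$-line has smooth generic fibre. If $G(t)$ is fertile for more than $2600$ points $t\in\Proj^1(\Q)$, then $X(\Q)$ is Zariski dense.
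\end{lemma}

\begin{proof}
Let $\iota$ be the covering involution. For a point $P$ on a smooth fibre $C$ over the $(x:z)$-line, let $\kappa(P)=[P-\iota P]\in\mathrm{Jac}(C)$. The map $\kappa:C\to\mathrm{Jac}(C)$ has degree $4$. So the closed locus $\Sigma$ on which $\kappa$ has order at most $12$ meets each smooth fibre in at most $\sum_{n\le12}4n^2=2600$ points.

The smooth fibres over the $t$-line are disjoint, and each dominates the $(x:z)$-line. Hence one of the fertile ones meets $\Sigma$ in only finitely many points. By Mazur's theorem \cite{Maz}, $\kappa(P)$ has infinite order for all but finitely many of its rational points $P$. Thus infinitely many fibres over the $(x:z)$-line have infinitely many rational points.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:K3}$]
The smoothness hypothesis of Lemma~\ref{lem:dense} holds for $G=gF$ when $F$ lies outside a proper subvariety. Apply case (A) of Theorem~\ref{thm:main} with $k=2$, $M=2601$ and $S_0$ empty.
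\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:44}$]
We first show that for each $\delta>0$ there is a finite set $\cD$ such that, for large $H$, all but $\delta H^5$ integral quartics of height at most $H$ have $df$ fertile for some $d\in\cD$.

By the Borel--Cantelli lemmas, almost every $f\in V_\A$ has two properties. First, $p^2\nmid\Delta(f_p)$ for all $p$ outside a finite set $S$ of places, which we take to contain $\infty$ and all small primes. Second, every reduced residue class contains infinitely many primes $q$ modulo which $f$ has a simple root. We may then choose $a=\pm q\prod_{p\in S}p^{e_p}$, with $q\notin S$ such a prime, so that $af_v$ takes a nonzero square value for each $v\in S$. Then $f\in\cL^a$.

So the sets $\cL^a$ cover $V_\A$ up to a null set. By Lemma~\ref{lem:els}, there is a finite set of $a$ such that all but $\delta H^5/2$ quartics of height at most $H$ have $af$ locally soluble for one of them. For each such $a$, let $\cD_a$ be the set given by Theorem~\ref{thm:twist} for a small $\delta'$, with $\cP$ the set of all primes. Then fewer than $\delta'|aH|^5$ of these forms $af$ fail to have a fertile twist by an element of $\cD_a$, since otherwise the theorem would apply to them. Taking $\delta'$ small and $\cD=\bigcup_a a\cD_a$ proves the assertion.

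Now fix a primitive $t\in\Z^2$ of height $|t|$, and let $F$ be a random form of bidegree $(4,4)$ and height at most $H$. Then $F(t)$ has height at most $5|t|^4H$. For $H\ge|t|^4$, each coefficient of $F(t)$ takes any given value with probability $O(1/(|t|^4H))$, and the five coefficients are independent. So for large $H$, the probability that no $dF(t)$ with $d\in\cD$ is fertile is $O(\delta)$, with an absolute constant.

Take $2\cdot2601\,|\cD|$ points $t$. By Markov's inequality, with probability $1-O(\delta)$ at least half of them have a fertile twist. In that event a single $d\in\cD$ serves for $2601$ of them, and Lemma~\ref{lem:dense} applies to $G=dF$ for all $F$ outside a proper subvariety.
\end{proof}

\subsection{The untwisted pencil}\label{sec:limit}

We close by explaining where the argument stops when $m=1$ and $g=1$. Our proofs compare an elliptic curve with its ramified twists, so they need fibres with reduction type $\mathrm I_0^*$ at auxiliary primes. If the resultant of $I(F(t))$ and $J(F(t))$ is not divisible by $p^2$, a pencil has no such fibre at $p\geq5$. Correspondingly, the bound in the proof of Lemma~\ref{lem:cusp} grows with $p$ when $m=1$.

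To treat that case by fibres of bounded height, one would need a positive proportion of curves of positive rank in small archimedean and congruence neighbourhoods that contain no pairs of twists. We do not know how to show even that the root number $-1$ occurs with positive density in every such neighbourhood. The Hasse principle for $100\%$ of the K3 surfaces in family No.~2 of \cite{BHK} therefore remains open.

\end{document}
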